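\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newenvironment{subproof}[1][\proofname]{\begin{proof}[#1]}{\end{proof}}
\newcommand{\claim}[1]{\medskip\noindent\underline{\bf Claim #1:}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}
\title[Surface Diffusion and Singularities with Bounded Slope]
{On Surface Diffusion Flow and Singularities with Bounded Slope}
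\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53E40, 35B44, 35K59; Secondary 35C06, 34M40}
\keywords{surface diffusion flow, critical spaces, continuation criteria, self--similar solutions, conical singularities, Stokes phenomenon}

\begin{abstract}
We prove that in all sufficiently high dimensions the surface diffusion flow has self--similar solutions which are smooth entire graphs of bounded slope and sharpen into a circular cone in finite time. Moreover, we show that the same singularity occurs for closed embedded hypersurfaces, which remain uniformly Lipschitz and form no neck. Hence a bound on the gradient in the scaling invariant supremum norm does not prevent blow--up, although a bound in any H\"older norm does.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the lifespan of solutions to the surface diffusion flow
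\begin{equation}\label{SDF}
V=\Delta_{\Gamma(t)}H
\end{equation}
of hypersurfaces $\Gamma(t)\subset\R^{n+1}$. We show that, for large $n$, the curvature can blow up in finite time while $\Gamma(t)$ remains a graph with uniformly bounded slope.

Here $V$ is the outer normal velocity and $H$ is the sum of the principal curvatures, taken to be positive on spheres. For the graph of a function $u=u(t,x)$, $x\in\R^n$, the flow reads
\begin{equation}\label{Graph}
\partial_tu=-\operatorname{div}\Big(\Big(W I-\frac{\nabla u\otimes\nabla u}{W}\Big)\nabla H\Big),
\quad H=\operatorname{div}\frac{\nabla u}{W},\quad W=\sqrt{1+|\nabla u|^2}.
\end{equation}
This equation is invariant under the scaling $u\mapsto\lambda^{-1}u(\lambda^4t,\lambda x)$, which preserves the supremum of $|\nabla u|$.

The theory of well--posedness has approached this critical level in several steps. Escher, Mayer and Simonett \cite{EMS98} treated initial data of class $bc^{2+\theta}$, where $bc$ denotes the little--H\"older spaces and $\theta\in(0,1)$. Asai \cite{Asai12} and LeCrone and Simonett \cite{LS20} lowered this to $bc^{1+\theta}$, see also \cite{LSS20}. Koch and Lamm \cite{KL12} obtained global solutions of \eqref{Graph} for data with small Lipschitz constant, and further results at the Lipschitz level are due to Chen, Hu and Nguyen \cite{CHN24}. Concerning large solutions, it is shown in \cite[Theorem 4.6(b)]{LS20} that a normal graph over a closed reference manifold exists globally, provided it keeps away from the boundary of a tubular neighborhood and its height function is bounded in $bc^{1+\theta}$ for some $\theta>0$.

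These results leave open whether one may take $\theta=0$. In other words, must the slope become unbounded when a singularity forms? For the mean curvature flow the answer is yes in every dimension, by the interior estimates of Ecker and Huisken \cite{EH91}. A solution of \eqref{Graph} can cease to be a graph \cite{EMP01}, but it is uniformly parabolic for as long as its slope is bounded.

We prove that the answer for \eqref{SDF} is no. In more detail, there are numbers $n_0$ and $L$ such that the following statements hold for every $n\ge n_0$.
\begin{itemize}
\item Equation \eqref{Graph} has a smooth, mean convex, self--similar solution on $(-\infty,0)\times\R^n$ with $|\nabla u|\le L$, which converges to a cone $\alpha|x|$, $\alpha>0$, as $t\to0$. The number of different cones obtained in this way tends to infinity with $n$. See Theorem~\ref{thm:Profile} and Corollary~\ref{cor:Entire}.
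\item Over every smooth closed embedded hypersurface in $\R^{n+1}$ there is a solution of \eqref{SDF} whose height function is as small as we please, has gradient at most $L$, and develops a conical point in finite time. See Theorem~\ref{thm:Height}. There are also solutions which form this singularity while remaining star--shaped and mean convex, see Corollary~\ref{cor:Star}.
\end{itemize}
Our argument gives no numerical value for $n_0$, and the question remains open for surfaces in $\R^3$. We make no assertion about the stability of these singularities.

The closest earlier result is due to Wheeler \cite{W26}, who proved that closed embedded surfaces in $\R^3$ can pinch off in finite time. His profile, which had been found numerically in \cite{WMVD98,BBW98}, is constructed with the help of interval arithmetic. It describes a neck collapsing onto the vertex of a double cone, so the limit is not a topological manifold and no Lipschitz bound holds. In our examples the limit is a Lipschitz hypersurface, isotopic to the initial one. To our knowledge, they are the first singularities of \eqref{SDF} of this kind.

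Regarding self--similar graphs, expanding solutions of small slope are provided by \cite{KL12}. For $n=1$, Rybka and Wheeler \cite{RW24} showed that a shrinking entire graph is a line if it satisfies a condition of asymptotic straightness. For the mean curvature flow, entire shrinking graphs are hyperplanes in all dimensions \cite{Wang11}. Theorem~\ref{thm:Profile} shows that no such Bernstein theorem holds for surface diffusion. We also mention the recent computer--assisted construction \cite{OAI26} of a shrinking profile for another fourth--order equation, the Calabi flow, in complex dimension ten.

Our approach uses no computer assistance. It starts from the observation that the equation for a radial profile becomes an equation of second order as $n\to\infty$. The limit equation has a two--parameter family of conical solutions. For finite $n$, however, the linearization at a cone has two exponentially growing modes, which the limit equation does not see. We eliminate both by solving the equation along the complex rays $\arg r=\pm\pi/4$, where it is hyperbolic uniformly in $n$, and returning to real $r$ with the Phragm\'en--Lindel\"of principle. This works for those limit profiles for which a Stokes constant has a simple zero, and we find infinitely many such profiles among the steep cones.

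The selection of similarity solutions by exponentially small terms was described formally by Chapman, Trinh and Witelski \cite{CTW13} for thin film rupture. Estimates along complex paths near a turning point, as in Section~\ref{sec:Limit}, are a known tool for slow--fast equations, see \cite{BFSW98}. The passage from a conical shrinker to a closed solution by adjusting finitely many modes has been carried out for second--order flows in \cite{St22,LZ24}, and for fourth--order flows in \cite{W26,OAI26}. Section~\ref{sec:Closed} is close in method to the last two papers. Since their statements do not cover our setting, we include a proof.

The paper is organized as follows. In Section~\ref{sec:Limit} we solve the limit problem. In Section~\ref{sec:Profile} we state and prove the main result, Theorem~\ref{thm:Profile}. In Section~\ref{sec:Closed} we apply it to closed hypersurfaces.

\section{The Limit Problem}\label{sec:Limit}

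In this section, we derive the equation for radial profiles and construct special solutions of its limit as $n\to\infty$. We look for solutions of \eqref{Graph} of the form
\begin{equation}\label{Ansatz}
u(t,x)=\lambda(t)\,U\big(|x|/\lambda(t)\big),\qquad \lambda(t):=(4n^2|t|)^{1/4},\quad t<0 .
\end{equation}
Let $\sigma:=U'(r)$ and $W:=\sqrt{1+\sigma^2}$. Then \eqref{Graph} becomes
\[
H=r^{1-n}\big(r^{n-1}\sigma/W\big)',\qquad r^{1-n}\big(r^{n-1}H'/W\big)'=n^2(U-r\sigma).
\]
With $\delta:=1/n$, $\kappa:=H/n$, $p:=\sigma/(rW)$ and $j:=\kappa'/(rW)$, this reads
\begin{equation}\label{Profile}
p+\delta rp'=\kappa,\qquad j+\delta rj'=U-r\sigma .
\end{equation}
For large $r$ we use the variables
\[
X:=r^4,\qquad a:=U/r,\qquad G:=r^3(r\sigma-U),\qquad\text{so that}\quad \sigma=a+G/X,
\]
and we denote $r\frac{d}{dr}$ by a dot. The \textit{limit problem} is \eqref{Profile} with $\delta=0$. It is equivalent to $\dot\sigma=\sigma W^2-GW^4$, and hence to the system
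\begin{equation}\label{Limit}
\frac{da}{dX}=\frac{G}{4X^2},\qquad
\frac{dG}{dX}=\frac{3G}{4X}+\frac14\big(\sigma W^2-GW^4\big).
\end{equation}
The right--hand side is a polynomial in $a$, $G$ and $1/X$, and we admit complex values for all variables.

\begin{prop}\label{prop:Sector}
Let $\alpha\in\C\setminus\{0\}$ with $|\arg\alpha|<1/20$. For $R$ sufficiently large, locally uniformly in $\alpha$, system \eqref{Limit} has a solution $y_\alpha=(a,G)$ on
\[
\Omega_R:=\{X\in\C:\ \Im X+|\Re X|>R\}
\]
which is holomorphic in $(\alpha,X)$ and satisfies, locally uniformly in $\alpha$,
\begin{equation}\label{SectorAsymp}
y_\alpha(X)=\Big(\alpha,\frac{\alpha}{1+\alpha^2}\Big)+O(1/|X|)
\quad\text{for } -\frac\pi8\le\arg X\le\frac{9\pi}8 .
\end{equation}
\end{prop}

\begin{proof}
Set $G_\alpha:=\alpha/(1+\alpha^2)$ and $c:=(1+\alpha^2)^2/4$, so that $|\arg c|<1/5$. The second equation in \eqref{Limit} has the form $dG/dX=-c(G-G_\alpha)+\mathcal N$, where $\mathcal N$ is a polynomial in $a-\alpha$, $G$, $1/X$ which vanishes for $a-\alpha=1/X=0$. For $X\in\Omega_R$, the half--line $X+e^{3\pi i/4}[0,\infty)$ lies in $\Omega_R$. Integrating along it from infinity, we consider
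\[
a(X)=\alpha+\int^X\frac{G(Y)}{4Y^2}\,dY,\qquad
G(X)=G_\alpha+\int^Xe^{c(Y-X)}\mathcal N(Y)\,dY .
\]
The kernel decays exponentially along the half--line, and $\int|Y|^{-2}|dY|\le C/R$. Substituting the first equation into the second, we thus obtain a contraction on the set of holomorphic functions with $|G-G_\alpha|\le1$, for $R$ large. Its fixed point is holomorphic in $\alpha$, and by uniqueness it does not depend on $R$. In the sector of \eqref{SectorAsymp} we have $|X+se^{3\pi i/4}|\ge(|X|+s)/C$, and \eqref{SectorAsymp} follows from the integral equations.
\end{proof}

\begin{thm}\label{thm:Limit}
There are arbitrarily large numbers $\alpha_*>0$ with the following properties.
\begin{itemize}
\item[{\bf (a)}] {\bf (Reality)} $y_{\alpha_*}(X)\in\R^2$ for large $X>0$.
\item[{\bf (b)}] {\bf (Nondegeneracy)} $\partial_\alpha y_\alpha(X)|_{\alpha=\alpha_*}\notin\R^2$ for large $X>0$.
\item[{\bf (c)}] {\bf (Regular Tip)} The function $U_*$ corresponding to $y_{\alpha_*}$ extends to a solution of the limit problem on $[0,\infty)$. It is a smooth function of $r^2$, and $U_*'/r>0$ on $[0,\infty)$.
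\end{itemize}
\end{thm}

\begin{remark}
For real $\alpha$, the formal power series solution of \eqref{Limit} at infinity has real coefficients, so property (a) cannot be read off from any finite number of terms. We detect it by comparing $y_\alpha$ with a real solution of the same asymptotic slope. The difference of the two is followed from a complex turning point to the real axis, and its argument turns out to increase without bound as $\alpha\to\infty$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:Limit}]
We introduce $Z:=Xa^2$, $v:=\sigma/a$ and $E:=a^{-2}$. Then $\dot Z=2(1+v)Z$ and $Z(v-1)=aG$, and \eqref{Limit} turns into
\begin{equation}\label{ZSystem}
\frac{dv}{dZ}=\frac{v^3-Z(v-1)(v^2+E)^2+Ev(2-v)}{2ZE(1+v)},\qquad
\frac{dE}{dZ}=-\frac{v-1}{v+1}\,\frac EZ .
\end{equation}
For steep cones $E$ is small, and solutions follow the curve $Zv(v-1)=1$. We parameterize this curve by means of
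\[
\Psi(\tau):=\int_{-3}^\tau\frac{(s+1)^2(s+3)^2}{8s^4}\,ds
=\frac18\Big(\tau-\frac{22}\tau-\frac{12}{\tau^2}-\frac3{\tau^3}\Big)+\log\frac\tau3-\frac7{18}-i\pi,
\]
where $0\le\arg\tau\le\pi$. Let $\psi_0:=\Psi(3)=-\frac{10}9-i\pi$, with $\arg\psi_0\in(-\pi,-\frac\pi2)$, and set
\[
\cD:=\{\psi:\ \Im\psi\ge-\pi,\ \arg\psi_0\le\arg\psi\le\pi\}\cup\{0\},\qquad
\cB:=\psi_0+[0,\infty).
\]

\claim{1} There is a continuous function $\tau$ on $\cD$, holomorphic in the interior, with $\Psi(\tau(\psi))=\psi$. It maps $\cB$ increasingly onto $[3,\infty)$, is bounded away from $0$ and $\pm1$, and satisfies $\tau\sim8\psi$ at infinity. It takes the value $-3$ only at $\psi=0$, where $(\tau+3)^3\sim486\psi$.

\begin{subproof}[Proof of Claim 1]
Let $\mathcal H:=\{|\tau|\ge3,\ \Im\tau\ge0\}$. The function $\Psi$ maps $(-\infty,-3]$ and $[3,\infty)$ increasingly onto $(-\infty,0]$ and $\cB$. On the semicircle,
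\[
\frac{d}{d\phi}\Psi(3e^{i\phi})=\frac{3i}4(1+\cos\phi)\Big(1+\frac{e^{-i\phi}}3\Big)^2,
\]
which has positive real and imaginary parts for $0<\phi<\pi$. Hence $\Psi$ is injective on $\partial\mathcal H$. Since $8\Psi(\tau)=\tau+O(\log|\tau|)$ at infinity, the argument principle shows that $\Psi$ maps $\mathcal H$ bijectively onto the closed region above $\Psi(\partial\mathcal H)$.

The rest of $\cD$ lies in the strip $-\pi<\Im\psi<0$. Now $\Psi$ has no critical points in the open upper half--plane, has imaginary part $0$ or $-\pi$ on $\R\setminus\{0\}$, and tends to infinity at $0$ and $\infty$. It is therefore a covering map over this strip, and the inverse extends to the strip with values in the open upper half--plane. Near $\psi_0$ it is the local inverse at the regular point $3$. Near $0$ it is a convergent series in $\psi^{1/3}$, because $\Psi(\tau)\sim(\tau+3)^3/486$. The remaining assertions follow by compactness.
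\end{subproof}

We now regard
\[
v_0:=\frac{\tau+1}{\tau-1},\qquad \xi:=2v_0-1=\frac{\tau+3}{\tau-1},\qquad
Z:=\frac1{v_0(v_0-1)},\qquad E_0:=\frac{(1+v_0)^3}{8v_0}
\]
as functions of $\psi\in\cD$. In this proof, a prime on a function of $\psi$ denotes $d/d\psi$. One computes
\[
Z'=\frac{2(1+v_0)E_0}{v_0^3\,\xi},\qquad
v_0'=-\frac{(1+v_0)^4(v_0-1)^2}{4v_0^2\,\xi^2},\qquad
\frac{E_0'}{E_0}=-\frac{v_0-1}{v_0+1}\,\frac{Z'}Z .
\]
Let $\eps\neq0$ be a small complex parameter with $|\arg\eps|<1/20$. The substitution
\[
v=v_0+(v_0-1)\xi w,\qquad E=\eps E_0e^{\eta}
\]
gives $Z(v-1)=(1+\xi w)/v_0$ and transforms \eqref{ZSystem} into
\begin{equation}\label{Normal}
\begin{aligned}
\eps w'={}&-e^{-\eta}\frac{v^3(1+v_0)}{v_0^3(1+v)}\big(1+(v_0-1)w\big)w\\
&+\frac{\eps E_0(1+v_0)}{(1+v)v_0^2\,\xi^2}\Big(v(2-v)-\frac{(1+\xi w)(2v^2+E)}{v_0}\Big)\\
&+\frac{\eps(1+v_0)^4(v_0-1)}{4v_0^2\,\xi^3}\big(1+(4v_0-3)w\big),\\
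\eta'={}&-\frac{4E_0(v_0-1)^2}{v_0^2(1+v)}\,w .
\end{aligned}
\end{equation}
We abbreviate this as $\eps w'=-w+f$, $\eta'=g$, and put $m(\psi):=|\eps|(1+1/|\psi|)$. By Claim 1, the functions $v_0$, $1/v_0$, $1/(1+v_0)$ and $\psi(v_0-1)$ are bounded on $\cD$, and $|\eps/\xi^3|\le Cm$. Hence there are absolute constants $c_0,C_0>0$ such that, for $|w|,|\eta|\le c_0$,
\begin{equation}\label{fgBounds}
\begin{gathered}
|f|\le C_0\big((|w|+|\eta|)|w|+m\big),\qquad
|\partial_wf|+|\partial_\eta f|\le C_0(|w|+|\eta|+m),\\
|g|\le\frac{C_0|w|}{1+|\psi|^2},\qquad |\partial_wg|\le\frac{C_0}{1+|\psi|^2},\qquad \partial_\eta g=0 .
\end{gathered}
\end{equation}
We will choose a constant $M$, then a large constant $N$, and then take $|\eps|$ small. Let
\[
\cD^0:=\{\psi\in\cD:\ \Im\psi\le-N|\eps|\},\qquad
\cD^+:=\{\psi\in\cD:\ \Re\psi+\Im\psi\ge N|\eps|\}.
\]
On both sets $|\psi|\ge N|\eps|/2$ and $m\le3/N$.

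\claim{2} The solution $(w^0,\eta^0)$ of \eqref{Normal} with value $(-3\eps,0)$ at $\psi_0$ exists on $\cD^0$, and $\eta^0$ has a limit $\eta_\infty$ at infinity. Set $\alpha(\eps):=(\eps e^{\eta_\infty})^{-1/2}$. Then the solution $(w^+,\eta^+)$ which corresponds to $y_{\alpha(\eps)}$ for large $|\psi|$ exists on $\cD^+$, and $\eta^+\to\eta_\infty$ at infinity. Both solutions depend holomorphically on $\eps$ and satisfy
\begin{equation}\label{Bootstrap}
|w|\le Mm,\qquad |\eta|\le|\eps|^{1/2}.
\end{equation}
In fact, $\eta=O(|\eps|\log(1/|\eps|))$.

\begin{subproof}[Proof of Claim 2]
Each $\psi\in\cD^0$ is reached from $\psi_0$ by following the segment $[\psi_0,0]$ and then moving horizontally to the right. Each $\psi\in\cD^+$ is reached from infinity along $\psi+e^{3\pi i/4}[0,\infty)$. These paths stay in the respective sets and depend continuously on $\psi$, so it suffices to continue the solutions along each of them. Their tangents make an angle of at most $\arctan(9\pi/10)<\frac\pi2-\frac1{10}$ with the positive real axis. Thus, if $\tilde\psi$ precedes $\psi$ on such a path at distance $\ell$ in arc length, then
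\[
|e^{(\tilde\psi-\psi)/\eps}|\le e^{-c\ell/|\eps|},\qquad m(\tilde\psi)\le(1+\ell/|\eps|)\,m(\psi)
\]
with an absolute constant $c>0$.

As long as \eqref{Bootstrap} holds, \eqref{fgBounds} gives $|f|\le2C_0m$, provided $N$ is large and $|\eps|$ is small in terms of $M$. Variation of constants then yields $|w|\le C_1m$ with an absolute constant $C_1\ge3$. Moreover, $\eta$ differs from its initial value by at most
\[
C_0M\int\frac{m}{1+|\psi|^2}\,|d\psi|\le CM|\eps|\log(1/|\eps|).
\]
With $M:=2C_1$, both inequalities in \eqref{Bootstrap} are strictly improved. So they persist along the whole path if they hold at its beginning and the initial value of $\eta$ is $O(|\eps|\log(1/|\eps|))$. This settles the case of $(w^0,\eta^0)$. Since $(\eta^0)'=O(|\psi|^{-2})$, the limit $\eta_\infty$ exists and is holomorphic in $\eps$.

Next, we have $|\arg\alpha(\eps)|<1/20$. Along $y_\alpha$, \eqref{SectorAsymp} gives $Z=\alpha^2X+O(1)$, while $Z\sim4\psi$ by Claim 1. Hence $y_\alpha$ can be written as a holomorphic function of $\psi$ for large $\psi\in\cD^+$. As $\psi\to\infty$ we find $\eta^+\to\eta_\infty$, and $Z(v-1)=aG$ shows that $w^+\to-1/(1+\alpha^2)$, which has modulus at most $2|\eps|$. So \eqref{Bootstrap} holds at the beginning of each path in $\cD^+$, and the preceding argument applies. Holomorphic dependence on $\eps$ follows from Proposition~\ref{prop:Sector} and the dependence of solutions on parameters.
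\end{subproof}

\claim{3} Suppose two solutions of \eqref{Normal} satisfy \eqref{Bootstrap} on a horizontal half--line in $\cD^0$, and their difference $(d_1,d_2)$ satisfies $d_2\to0$ at infinity. Then
\begin{equation}\label{Cone}
|d_2|\le|d_1|\qquad\text{and}\qquad |\eps d_1'+d_1|\le C(m+|\eps|^{1/2})|d_1|
\end{equation}
on this half--line. In particular, $d_1$ has no zeros unless the solutions coincide.

\begin{subproof}[Proof of Claim 3]
By \eqref{fgBounds},
\[
|\eps d_1'+d_1|\le2C_0(Mm+|\eps|^{1/2})(|d_1|+|d_2|),\qquad |d_2'|\le\frac{C_0|d_1|}{1+|\psi|^2},
\]
and we may assume $2C_0(Mm+|\eps|^{1/2})\le1/8$. At a point where $|d_1|=|d_2|>0$ it follows that $(\log|d_1/d_2|)'\le-1/(2|\eps|)+C_0<0$. Suppose $|d_1|<|d_2|$ at some point. As long as this inequality holds, $|(\log|d_2|)'|\le C_0/(1+|\psi|^2)$, so $d_2$ stays away from zero. Therefore the inequality holds on the rest of the half--line and $d_2$ does not tend to zero, a contradiction. This proves the first inequality in \eqref{Cone}, and the second follows from it.
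\end{subproof}

Let $\psi_1:=4-i\pi\in\cB\cap\cD^+$ and $D(\eps):=w^+(\psi_1)-w^0(\psi_1)$.

\claim{4} For small $|\eps|$ we have $D(\eps)\ne0$, and for real $\eps>0$
\begin{equation}\label{Winding}
\frac{d}{d\eps}\arg D(\eps)=-\frac{\pi}{\eps^2}+O(\eps^{-3/2}).
\end{equation}

\begin{subproof}[Proof of Claim 4]
Put $\psi=\eps\omega$. For small $|\eps|$, the functions $w^0(\eps\omega)$ and $w^+(\eps\omega)$ are defined on any given compact subset of
\[
\big\{|\omega|>10N,\ -\tfrac{9\pi}{16}<\arg\omega<-\tfrac\pi{16}\big\}
\quad\text{and}\quad
\big\{|\omega|>10N,\ -\tfrac{3\pi}{16}<\arg\omega<\tfrac{9\pi}{16}\big\},
\]
respectively. By \eqref{Bootstrap} they form normal families, and each limit as $\eps\to0$ satisfies $|w|\le M/|\omega|$. As $\psi\to0$ we have $v_0\to\frac12$ and $\xi^3\sim-\frac{243}{32}\psi$. So \eqref{Normal} shows that each limit solves the Riccati equation
\[
\frac{dw}{d\omega}=-w+\frac{w^2}2+\frac{1-w}{3\omega}.
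\]
Writing $1-w=2\varphi_\omega/\varphi$ we get $\varphi_{\omega\omega}+\varphi_\omega/(3\omega)=\varphi/4$. This is Airy's equation $\varphi_{xx}=x\varphi$ in the variable $x=(3\omega/4)^{2/3}$.

Since $\varphi_\omega/\varphi=\frac12+O(1/|\omega|)$, the function $\varphi$ decays along the rays in its domain on which $\Re\omega<0$. For a limit of $w^0$ these rays have $-\frac{3\pi}8<\arg x<-\frac\pi3$, which forces $\varphi$ to be a multiple of $\operatorname{Ai}(e^{2\pi i/3}x)$. For a limit of $w^+$ we obtain in the same way a multiple of $\operatorname{Ai}(e^{-2\pi i/3}x)$. Thus both limits are unique. They differ at every common point, as the Wronskian of these two Airy functions is not zero. We fix such a point $\omega_1$ and conclude that $d_1:=w^+-w^0$ satisfies $d_1(\eps\omega_1)\to d_*\ne0$ as $\eps\to0$.

The set $\cD^0\cap\cD^+$ is convex and is a union of horizontal half--lines. By Claim 3, $d_1$ has no zeros there. Integrating $d_1'/d_1$ along the segment from $\eps\omega_1$ to $\psi_1$ and using \eqref{Cone}, we obtain a continuous, hence holomorphic, branch
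\[
\log D(\eps)=-\psi_1/\eps+O(|\eps|^{-1/2}),\qquad |\arg\eps|<1/20 .
\]
Cauchy's estimate now gives \eqref{Winding}, because $\Im\psi_1=-\pi$.
\end{subproof}

By \eqref{Winding}, there are arbitrarily small real $\eps_*>0$ with $D(\eps_*)<0$. We fix one and set $\alpha_*:=\alpha(\eps_*)\sim\eps_*^{-1/2}$. For real $\eps$, system \eqref{Normal} has real coefficients on $\cB$, so that $w^0$ and $\eta^0$ are real on $\cB$ and $\alpha(\eps)$ is real.

\medskip
(a) For $\eps=\eps_*$ the number $w^+(\psi_1)$ is real. Applying Claim 3 to $(w^+,\eta^+)$ and its complex conjugate on $\psi_1+[0,\infty)$, we see that they coincide. Hence $X=ZE$, $a=E^{-1/2}$ and $G=Z(v-1)/a$ are real along this half--line, which proves (a).

\medskip
(b) Let $X_1>0$ be large. For $y\in\C^2$ near $y_{\alpha_*}(X_1)$, convert the data $(X_1,y)$ into data for \eqref{ZSystem}, solve that system up to $Z(\psi_1)$, and call the resulting value of $v$ there $\mathcal T(y)$. The map $\mathcal T$ is holomorphic, and it is real on real arguments. For $\eps$ near $\eps_*$,
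\[
\mathcal T\big(y_{\alpha(\eps)}(X_1)\big)=\big(v_0+(v_0-1)\xi w^+\big)(\psi_1).
\]
If $\partial_\alpha y_\alpha(X_1)$ were real at $\alpha_*$, then $dD/d\eps$ would be real at $\eps_*$. This contradicts \eqref{Winding}.

\medskip
(c) Let $\eps=\eps_*$. We first find $\psi_2\in[\psi_0,\psi_1]$ such that $(w^+,\eta^+)$ extends along $\cB$ to $\psi_2$, satisfies \eqref{Bootstrap} there, and has $w^+(\psi_2)\le-3\eps$. If this holds at $\psi_1$ we are done. Otherwise we continue the solution to the left. As long as $-3\eps<w^+<w^0$, we have $|w^+|\le Mm$, and the bound for $\eta^+$ follows from \eqref{fgBounds}. By Claim 3, $w^+$ cannot reach $w^0$. Since $w^0(\psi_0)=-3\eps$, it must reach the value $-3\eps$.

On $\psi_2+[0,\infty)$ we have $v,E>0$ and $d\log X/d\log Z=2/(1+v)>0$. So $U_*$ is a solution with $\sigma>0$ on an interval $[r_2,\infty)$, where $r_2$ corresponds to $\psi_2$. To continue it to $r=0$, we set $\rho:=r^2/2$ and $P:=r/\sigma$. The limit problem becomes
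\begin{equation}\label{Tip}
\frac{dU}{d\rho}=\frac1P,\qquad P\frac{dP}{d\rho}=\chi-1,\qquad
\chi:=\frac{GW^4}{\sigma^3}=\frac{(2\rho-UP)(P^2+2\rho)^2}{P^2},
\end{equation}
which is regular for $P>0$, also at $\rho=0$. On $\cB$ we have $1<v_0\le2$, $\xi\ge1$ and $E_0\le v_0^2$. Hence, at $\psi_2$,
\[
\chi=(1+\xi w^+)\frac v{v_0}\Big(1+\frac E{v^2}\Big)^2\le(1-3\eps)\big(1+\eps+o(\eps)\big)^2<1 .
\]
Moreover, $Z$, $v$ and $E/\eps$ are bounded above and below at $\psi_2$, independently of $\eps$. The corresponding positive values of $\rho,U,P$ therefore satisfy
\[
\rho_2=O(\eps^{1/2}),\qquad U_2=O(\eps^{-1/4}),\qquad P_2=O(\eps^{3/4}).
\]

We solve \eqref{Tip} for decreasing $\rho\in[0,\rho_2]$. At a point where $\chi=1$ we have $2\rho-UP>0$ and
\[
\frac{d\chi}{d\rho}=\frac1{2\rho-UP}+\frac4{P^2+2\rho}>0 .
\]
So the inequality $\chi<1$ persists, and consequently $P\ge P_2$ and $U_2-\rho_2/P_2\le U\le U_2$. While $1\le P\le2$, we have $|dP/d\rho|\le1+25U_2$. As $\rho_2(1+25U_2)=O(\eps^{1/4})$, the function $P$ cannot reach the value $2$. The solution thus extends smoothly to $\rho=0$ with $U'/r=1/P>0$. This completes the proof.
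\end{proof}

\section{Self--Similar Solutions of \eqref{Graph}}\label{sec:Profile}

With the limit profiles at hand, we show that each of them persists for large finite $n$.

\begin{thm}\label{thm:Profile}
Let $\alpha_*$ and $U_*$ be as in Theorem~\ref{thm:Limit}. There exists $n_0$ such that for each $n\ge n_0$ equation \eqref{Profile}, with $\delta=1/n$, has a solution $U_n$ on $[0,\infty)$ with the following properties.
\begin{itemize}
\item[{\bf (a)}] {\bf (Bounded Slope)} $U_n$ is a smooth function of $r^2$, and $U_n'\to U_*'$ uniformly on $[0,\infty)$ as $n\to\infty$.
\item[{\bf (b)}] {\bf (Conical End)} There are numbers $\alpha_n\to\alpha_*$ such that, for every $i\ge0$,
\[
\partial_r^i\big(U_n(r)-\alpha_nr\big)=O(r^{-3-i})\qquad\text{as } r\to\infty .
\]
\item[{\bf (c)}] {\bf (Mean Convexity)} There is $c>0$ such that $H\ge c/(1+r)$.
\end{itemize}
\end{thm}

Before giving the proof, we record what this means for the flow.

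\begin{cor}\label{cor:Entire}
For $n\ge n_0$, formula \eqref{Ansatz} with $U=U_n$ defines a smooth solution $u$ of \eqref{Graph} on $(-\infty,0)\times\R^n$. Its gradient is bounded independently of $t$ and $n$, and
\[
\sup_x|\nabla^2u(t,x)|=c_n|t|^{-1/4}\qquad\text{with } c_n>0 .
\]
As $t\to0$ it converges uniformly to $\alpha_n|x|$, and it extends smoothly to $\{t\le0\}\setminus\{(0,0)\}$. Given $k\in\mathbb N$, for all sufficiently large $n$ there are $k$ such solutions with different cones.
\end{cor}

Indeed, (b) gives $|\nabla^i(u-\alpha_n|x|)|\le C_i|t|\,|x|^{-3-i}$ for $|x|\ge|t|^{1/4}$, and the time derivatives are then controlled by \eqref{Graph}. For the last assertion one uses $k$ different values of $\alpha_*$.

\begin{proof}[Proof of Theorem~\ref{thm:Profile}]
We treat $\delta=1/n$ as a small parameter. Let $\zeta:=\log r$, so that the dot denotes $d/d\zeta$ and $X=e^{4\zeta}$. Set
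\[
s:=\sigma/W,\qquad k:=\dot s,\qquad l:=r^3j+(1-\delta)\sigma/W^2 .
\]
Then $\dot\sigma=W^3k$ and $r\kappa=(1-\delta)s+\delta k$, and for $r>0$ equation \eqref{Profile} is equivalent to
\begin{equation}\label{Exterior}
\begin{aligned}
\dot a&=G/X,\qquad\qquad \dot G=3G+XW^3k,\qquad\qquad \delta\dot k=-(1-2\delta)k+Wl,\\
\delta\dot l&=-(1-3\delta)l-G+(1-\delta)\Big((1-3\delta)\frac\sigma{W^2}+\delta\,\frac{1-\sigma^2}Wk\Big).
\end{aligned}
\end{equation}
We will solve this system on the half--strip
\[
\bS:=\big\{\zeta\in\C:\ |\Im\zeta|\le\min\{\pi/4,\ \Re\zeta-\zeta_0\}\big\},
\]
whose upper boundary we call $\Lambda$. Here $\zeta_0\in\R$ is large and fixed. By Theorem~\ref{thm:Limit}(a) and Schwarz reflection, $y_{\alpha_*}$ extends from the upper half of $\bS$ to a holomorphic solution $(a_*,G_*)$ of the limit problem on $\bS$. Its slope $\sigma_*$ is uniformly close to $\alpha_*$, so $W$ is well defined nearby. The corresponding functions $l_*=\sigma_*/W_*^2-G_*$ and $k_*=W_*l_*$ are $O(1/|X|)$ by \eqref{SectorAsymp}, and so are their derivatives, by Cauchy's estimate.

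Let $\omega:=1+\delta^{1/3}e^{4\zeta/3}$. On $\bS$, $|\omega|$ is comparable to $(1+\delta|X|)^{1/3}$, and $\dot\omega/\omega$ is bounded. In terms of
\[
z=(a,G,K,L):=(a,G,\omega^2k,\omega l),
\]
system \eqref{Exterior} takes the form
\begin{equation}\label{Weighted}
\Theta\dot z=F(\zeta,z)+\delta R(\zeta,z),\qquad
\Theta:=\operatorname{diag}\Big(X,\frac{\omega^2}X,\frac\delta\omega,\frac\delta\omega\Big),
\end{equation}
where
\[
F:=\Big(G,\ \ W^3K+\frac{3\omega^2}XG,\ \ WL-\frac K\omega,\ \ \frac\sigma{W^2}-G-\frac L\omega\Big).
\]
Let $z_*:=(a_*,G_*,\omega^2k_*,\omega l_*)$. The functions $F$ and $R$ are holomorphic, and real for real arguments. They are bounded, uniformly in $\delta$, for $\zeta\in\bS$ and $z$ in a ball of fixed radius around $z_*(\zeta)$. Furthermore,
\begin{equation}\label{Small}
|\omega^2/X|+|K_*|+|L_*|\le C|X|^{-1/3},\qquad |\Theta\dot z_*-F(\zeta,z_*)|\le C\delta .
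\end{equation}
We first study the linear problem
\begin{equation}\label{Linear}
\cL_\delta z:=\Theta\dot z-\partial_zF(\zeta,z_*)z=f\qquad\text{on }\Lambda
\end{equation}
for bounded continuous $f$, including the case $\delta=0$, in which the last two equations are algebraic. We use the maximum norm on $\C^4$ and write $\|\cdot\|$ for the supremum over $\Lambda$. Constants are independent of $\delta$ unless indicated.

\claim{1} For small $\delta\ge0$, the bounded solutions of \eqref{Linear} form a complex affine space, of dimension three if $\delta>0$ and of dimension one if $\delta=0$. They satisfy
\begin{equation}\label{Apriori}
\|z\|\le C\big(|z(\zeta_0)|+\|f\|\big).
\end{equation}

\begin{subproof}[Proof of Claim 1]
On a compact initial piece of $\Lambda$, the last two equations read
\[
\delta\dot L=-L+O(|a|+|G|+|f|),\qquad \delta\dot K=-K+O(|a|+|G|+|L|+|f|).
\]
The tangent of $\Lambda$ makes an angle of at most $\pi/4$ with the real axis. So variation of constants bounds first $L$ and then $K$ in terms of $|z(\zeta_0)|$, $\|f\|$ and the maximum of $|a|+|G|$ over the preceding part of $\Lambda$. Gronwall's inequality for the first two equations then gives the bound \eqref{Apriori} on this piece, for every solution.

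It remains to consider a half--line $\zeta_1+[0,\infty)\subset\Lambda$ with $\Re\zeta_1$ large. There $X=-|X|$. Put $W_\infty:=\sqrt{1+\alpha_*^2}$, $k:=K/\omega^2$ and $l:=L/\omega$. By \eqref{Small}, problem \eqref{Linear} consists of $X\dot a=G+f_1$ and
\[
\dot G=-|X|\big(W_\infty^3k+\omega^{-2}e_1\big),\quad
\delta\dot k=-k+W_\infty l+\omega^{-1}e_2,\quad
\delta\dot l=-l-G+e_3,
\]
where the $e_i$ are linear in $(z,f)$ and
\begin{equation}\label{Errors}
|e_i|\le C\big(|a|+|f|+(|X|^{-1/3}+\delta)|z|\big).
\end{equation}
Define $q\ge0$ by $q(1+q)^2=\delta W_\infty^4|X|$, and let $\vartheta:=q/(1+q)$. Then $1+q$ is comparable to $|\omega|$, and $0\le\dot q\le4q$. The quantity
\[
\delta/q=(1+q)^2/(W_\infty^4|X|)=O(|X|^{-1/3})
\]
is defined by its second expression if $\delta=0$. In place of $(G,K,L)$ we use the uniformly equivalent variables
\[
z_2:=(1+q)^2k/W_\infty,\qquad z_3:=(1+q)l,\qquad z_1:=G-\vartheta(z_2+z_3).
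\]
A direct computation gives, with new errors which again satisfy \eqref{Errors},
\begin{equation}\label{Triangular}
\begin{gathered}
\frac\delta q\,\dot z_1=z_1+e_1,\\
\frac\delta{1+q}\,\dot z_2=-(1-\vartheta)z_2+z_3+e_2,\qquad
\frac\delta{1+q}\,\dot z_3=-\vartheta z_2-z_3-z_1+e_3 .
\end{gathered}
\end{equation}

Regard $e=(e_1,e_2,e_3)$ for the moment as a given bounded function. The first equation has exactly one bounded solution, and $\sup|z_1|\le\sup|e_1|$. The derivative of the positive definite form $\mathcal V:=|z_2|^2+\Re(z_2\bar z_3)+|z_3|^2$ along the vector field $(-(1-\vartheta)z_2+z_3,\,-\vartheta z_2-z_3)$ equals
\[
-(1-\vartheta)\big(2|z_2|^2+|z_3|^2\big)-\vartheta\mathcal V\le-\tfrac12\mathcal V .
\]
Hence, for $\delta>0$ and arbitrary values at $\zeta_1$,
\[
\sup|(z_2,z_3)|\le C\big(|(z_2,z_3)(\zeta_1)|+\sup|e|\big).
\]
For $\delta=0$, the functions $z_2,z_3$ are determined algebraically and are bounded by $C\sup|e|$. Finally,
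\[
\sup|a|\le|a(\zeta_1)|+|X(\zeta_1)|^{-1}\sup|G+f_1| .
\]
By \eqref{Errors}, the affine map $e\mapsto z\mapsto e$ has Lipschitz constant at most $C(|X(\zeta_1)|^{-1/3}+\delta)$. This is at most $1/2$ if $\Re\zeta_1$ is large and $\delta$ is small. Thus there is exactly one bounded solution with prescribed $(a,z_2,z_3)(\zeta_1)$ if $\delta>0$, or with prescribed $a(\zeta_1)$ if $\delta=0$. It is bounded by $C(|z(\zeta_1)|+\|f\|)$, and the claim follows.
\end{subproof}

\claim{2} For small $\delta>0$ and $b\in\R^2$, problem \eqref{Linear} has a unique bounded solution with
\begin{equation}\label{BC}
(a,G)(\zeta_0)\in\R^2,\qquad (K,L)(\zeta_0)=b,
\end{equation}
and $\|z\|\le C(|b|+\|f\|)$. For $\delta=0$, every bounded solution with $(a,G)(\zeta_0)\in\R^2$ satisfies $\|z\|\le C\|f\|$.

\begin{subproof}[Proof of Claim 2]
Let first $\delta=0$ and $f=0$. Eliminating $K$ and $L$, we obtain the linearization of \eqref{Limit} at $y_{\alpha_*}$. By Claim 1 and \eqref{SectorAsymp}, its solutions which are bounded on $\Lambda$ are the functions $c\,\partial_\alpha y_\alpha|_{\alpha=\alpha_*}$, $c\in\C$. If such a solution is real at $\zeta_0$, then it is real on $[\zeta_0,\infty)$. Its first component tends to $c$ there, so $c$ is real, and Theorem~\ref{thm:Limit}(b) implies $c=0$.

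Suppose now that one of the estimates fails. Then there are $\delta_i\ge0$ with $\delta_i\to0$ and solutions $z_i$ with $\|z_i\|=1$, $\|f_i\|\to0$, $(K_i,L_i)(\zeta_0)\to0$ if $\delta_i>0$, and $(a_i,G_i)(\zeta_0)\in\R^2$. By \eqref{Apriori}, $(a_i,G_i)(\zeta_0)$ stays away from zero. The first two equations show that $(a_i,G_i)$ is locally equi--Lipschitz. So along a subsequence $(a_i,G_i)$ converges locally uniformly, and $(K_i,L_i)$ converges weakly$^*$ in $L_\infty(\Lambda)$. The limit solves $\cL_0z=0$ in the sense of distributions, and therefore classically. It is bounded, and $(a,G)(\zeta_0)$ is real and not zero. This contradicts the first paragraph.

The estimate implies uniqueness. By Claim 1, the initial values of bounded solutions form a complex affine hyperplane in $\C^4$. Existence thus amounts to solving two real linear equations for the two real unknowns $(a,G)(\zeta_0)$, and it follows from uniqueness.
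\end{subproof}

Let $\mathbb X$ be the real Banach space of bounded continuous functions $z:\bS\to\C^4$ which are holomorphic in the interior and satisfy $z(\bar\zeta)=\overline{z(\zeta)}$. We use the Phragm\'en--Lindel\"of principle in the following form, valid because $\bS$ has width $\pi/2$. If a continuous function on $\bS$ is holomorphic in the interior and bounded by $C\exp(Ce^{\beta\Re\zeta})$ for some $\beta<2$, then its modulus has the same supremum on $\bS$ as on $\partial\bS$. In particular, $\|\cdot\|$ is the supremum norm of $\mathbb X$.

\claim{3} There is $b_0>0$ such that, for small $\delta>0$ and $b\in\R^2$ with $|b|\le b_0$, system \eqref{Weighted} has a solution $z_*+z^{\delta,b}$, where $z^{\delta,b}\in\mathbb X$ satisfies \eqref{BC}, depends continuously on $b$, and
\begin{equation}\label{Close}
\|z^{\delta,b}\|\le C(|b|+\delta).
\end{equation}
The first two components of $z^{\delta,b}(\zeta_0)$ tend to zero as $\delta\to0$, uniformly in $b$.

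\begin{subproof}[Proof of Claim 3]
Let $f\in\mathbb X$ and let $z$ be the solution from Claim 2. Since the equation is linear and $\bS$ is convex, $z$ extends to a holomorphic solution on $\bS$. Its value at $\zeta_0$ is real, so $z(\bar\zeta)=\overline{z(\zeta)}$, and $z$ is bounded on all of $\partial\bS$. Since $|\Theta^{-1}|\le C_\delta|X|^{1/3}$, Gronwall's inequality gives
\[
|z(\zeta)|\le C_\delta\exp\big(C_\delta\, e^{\frac43\Re\zeta}\big).
\]
As $4/3<2$, we conclude that $z\in\mathbb X$. Thus Claim 2 holds in $\mathbb X$ with the same constant.

The function $z_*+z$ solves \eqref{Weighted} if and only if
\[
\cL_\delta z=Q(z)+\delta R(\cdot,z_*+z)+F(\cdot,z_*)-\Theta\dot z_*,
\]
where $Q$ is the quadratic Taylor remainder of $F$ at $z_*$. By Cauchy's estimate, $\|Q(z)-Q(\tilde z)\|\le C(\|z\|+\|\tilde z\|)\|z-\tilde z\|$ on a fixed ball, and $R$ is Lipschitz there. In view of \eqref{Small}, the contraction mapping principle yields $z^{\delta,b}$ and \eqref{Close}.

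Finally, let $\delta_i\to0$ and $|b_i|\le b_0$. We pass to a limit $z$ on $\Lambda$ as in Claim 2. This is legitimate because $F$ is affine in $(K,L)$ for fixed $(a,G)$. The limit satisfies $\cL_0z=Q(z)$, is continuous, and has real $(a,G)(\zeta_0)$. Claim 2 gives $\|z\|\le C\|z\|^2$, while $\|z\|\le Cb_0$. For $b_0$ small this forces $z=0$, which proves the last assertion.
\end{subproof}

Let $r_0:=e^{\zeta_0}$. For $c$ in a small closed disk $B\subset\R^2$ around $0$, let $U^{0,c}$ be the solution of the limit problem with $(a,G)=(a_*,G_*)+c$ at $r_0$. Since \eqref{Tip} is regular along $U_*$, this is a smooth function of $\rho=r^2/2\in[0,r_0^2/2]$ and of $c$.

\claim{4} For small $\delta>0$ and $c\in B$, equation \eqref{Profile} has a solution $U^{\delta,c}$ on $[0,r_0]$ which is smooth in $\rho$. Its quantities $U,\kappa,p,j,k$ are continuous in $c$ and converge to those of $U^{0,c}$ as $\delta\to0$, uniformly in $(r,c)$.

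\begin{subproof}[Proof of Claim 4]
Let $(\mathcal Mg)(\rho):=\frac n2\int_0^1\nu^{n/2-1}g(\nu\rho)\,d\nu$. Then \eqref{Profile} follows from
\[
U_\rho=pW,\quad \kappa_\rho=jW,\quad p=\mathcal M\kappa,\quad j=\mathcal M(U-2\rho pW),\quad W=(1-2\rho p^2)^{-1/2},
\]
and the limit problem is obtained by replacing $\mathcal M$ with the identity. We give $U$ and $\kappa$ the values of the solution $U^{0,c}$ at $\rho=0$. We have
\[
|\mathcal Mg(\rho)|\le\max_{[0,\rho]}|g|,\qquad |\mathcal Mg-g|\le2\delta\rho\max|g_\rho| .
\]
So this is a Volterra system for $(U,\kappa)$ whose right--hand side is Lipschitz near the limit solution, uniformly in $\delta$, and the limit solution satisfies it up to an error $O(\delta)$. Successive approximation and Gronwall's inequality give existence, continuity in $c$, and convergence of $U,\kappa,p,j$. As $\mathcal M$ preserves each $C^i$, the solution is smooth. Lastly, $\kappa_\rho=jW$ converges uniformly, hence so do $p_\rho=\frac n2\int_0^1\nu^{n/2}\kappa_\rho(\nu\rho)\,d\nu$ and $k=r(p+2\rho p_\rho)$.
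\end{subproof}

We now match the two families at $r_0$. By Claim 4, the value of $z-z_*$ at $\zeta_0$ for the solution $U^{\delta,c}$ has the form
\[
\big(c+o(1),\ b_\delta(c)\big),\qquad |b_\delta(c)|\le C|c|+o(1),
\]
uniformly in $c\in B$ as $\delta\to0$. Shrinking $B$, we may assume $|b_\delta(c)|\le b_0$. By Claim 3, this value equals $z^{\delta,b_\delta(c)}(\zeta_0)$ if and only if $c=\Phi_\delta(c)$, where $\Phi_\delta:B\to\R^2$ is continuous and tends to zero uniformly. Brouwer's theorem provides a solution $c_\delta$ for small $\delta$, and $c_\delta\to0$. The two pieces then form a smooth solution $U_n$ of \eqref{Profile} on $[0,\infty)$. Moreover $b_\delta(c_\delta)\to0$, so $\|z-z_*\|\to0$ by \eqref{Close}.

Together with Claim 4 this proves (a). It also proves (c), because $\kappa\to U_*'/(rW_*)>0$ on $[0,r_0]$, and $r\kappa=(1-\delta)s+\delta k$ is bounded below on $[r_0,\infty)$. Since $G$ is bounded and holomorphic on $\bS$, all its derivatives are bounded on $[\zeta_0+1,\infty)$. Assertion (b) now follows by integrating $\dot a=Ge^{-4\zeta}$.
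\end{proof}

\section{Applications to Closed Hypersurfaces}\label{sec:Closed}

In this section, we show that the singularity of Corollary~\ref{cor:Entire} occurs for closed hypersurfaces. We fix $n\ge n_0$, the solution $u$ of that corollary, and $\alpha:=\alpha_n$. From now on constants may depend on $n$. We use the classical Schauder theory for uniformly parabolic equations of order four, namely the solvability of the Cauchy problem and the local estimates, including those up to the initial time, see \cite{Ei69,So65}.

\subsection{Linearization at the Self--Similar Solution}

The linearization of \eqref{Graph} at $u$ is a uniformly parabolic operator
\[
\cP_0=\partial_t+\sum_{1\le|\beta|\le4}a_\beta(t,x)\,\partial_x^\beta .
\]
Its coefficients are smooth on $\{t\le0\}\setminus\{(0,0)\}$, and $a_\beta(\lambda^4t,\lambda x)=\lambda^{|\beta|-4}a_\beta(t,x)$. Let $d(t,x):=(|t|+|x|^4)^{1/4}$. For an interval $J\subset(-\infty,0)$ and $(t_0,x_0)\in J\times\R^n$, put $d_0:=d(t_0,x_0)$ and
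\[
Q(t_0,x_0):=\{(t,x)\in J\times\R^n:\ 0\le t_0-t\le d_0^4,\ |x-x_0|\le d_0/4\}.
\]
We define
\[
\|w\|_{k,\gamma}:=\sup_{(t_0,x_0)}d_0^{-\gamma}\,\big\|w(t_0+d_0^4\,\cdot\,,x_0+d_0\,\cdot\,)\big\|_{C^{k+1/2}_{\rm par}},\qquad k\in\{0,4\}.
\]
Here $C^{k+1/2}_{\rm par}$ is the parabolic H\"older norm, of order $k+\frac12$ in $x$ and a quarter of that in $t$, on the rescaled cylinder $Q(t_0,x_0)$. Likewise, $F_\gamma$ denotes the space of functions on $\R^n$ for which the corresponding weighted $C^{4+1/2}$ norm $|\cdot|_\gamma$ at $t=-1$ is finite.

\begin{prop}\label{prop:Inverse}
There are $\gamma\in(1,2)$ and $C>0$ such that for every $J=[-T,0)$ the operator $\cP_0$ has a linear right inverse $\cR_0$ with
\[
\|\cR_0f\|_{4,\gamma}\le C\|f\|_{0,\gamma-4},\qquad (\cR_0f)(-T,x)=0\quad\text{for } |x|\ge CT^{1/4}.
\]
\end{prop}

\begin{proof}
By scaling we may take $T=1$. Let $1\le\gamma\le2$ and $J=[-1,t_1]$ with $t_1<0$. On $J$ the coefficients and their derivatives are bounded. Conjugating with $(1+|x|^2)^{\gamma/2}$, we see that for $\|f\|_{0,\gamma-4}<\infty$ and $g\in F_\gamma$ the problem
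\[
\cP_0w=f,\qquad w(-1)=g
\]
has a unique solution of polynomial growth, and $\sup d^{-\gamma}|w|\le C(t_1)(\|f\|_{0,\gamma-4}+|g|_\gamma)$. On the rescaled cylinders the coefficients are uniformly smooth. The local Schauder estimates therefore give, with $C$ independent of $t_1$,
\[
\|w\|_{4,\gamma}\le C\big(\|f\|_{0,\gamma-4}+|g|_\gamma+\sup d^{-\gamma}|w|\big).
\]
Let $A\ge1$ and $\mathcal C:=\{(t,x)\in J\times\R^n:|x|\le A|t|^{1/4}\}$. For $(t,x)\notin\mathcal C$ we integrate $\partial_tw$ from $t':=\max\{-1,-|x|^4/A^4\}$ to $t$. On this interval $|x|\le d\le2|x|$, so that
\[
|w(t,x)|\le|w(t',x)|+CA^{-4}|x|^\gamma\|w\|_{4,\gamma}.
\]
Either $t'=-1$ or $(t',x)\in\mathcal C$. Fixing $A$ large, we can absorb the last term and obtain
\begin{equation}\label{Core}
\|w\|_{4,\gamma}\le C\Big(\|f\|_{0,\gamma-4}+|g|_\gamma+\sup_{\mathcal C}d^{-\gamma}|w|\Big),
\end{equation}
again with $C$ independent of $t_1$.

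For $f=0$ define $(Sg)(x):=w(-1/16,x/2)$. This operator is bounded on each $F_\gamma$. Let $F$ be the closure in $F_2$ of the compactly supported elements. It contains $F_\gamma$ for $\gamma<2$, and so it is invariant under $S$. By homogeneity, $S^ig=w(-16^{-i},2^{-i}\,\cdot\,)$. Hence \eqref{Core} with $\gamma=2$ and $t_1=-16^{-i}$ yields
\[
|S^ig|_2\le C4^{-i}|g|_2+C_i\sup_{\mathcal C}|w| .
\]
The set $\mathcal C$ is compact, and the map $g\mapsto w|_{\mathcal C}$ is compact into $C(\mathcal C)$ by the Arzel\`a--Ascoli theorem. Thus $S^i$ maps the unit ball of $F$ to a set whose measure of noncompactness is at most $2C4^{-i}$. By Nussbaum's formula \cite{Nu70}, the essential spectral radius is the limit of the $i$-th roots of these measures, so it is at most $1/4$. That is, the spectrum of $S$ in $\{|z|>1/4\}$ consists of isolated eigenvalues of finite algebraic multiplicity.

We choose $\gamma\in(1,2)$ such that the circle $|z|=2^{-\gamma}$ does not meet the spectrum. Let $\Pi$ be the spectral projection for its exterior, and let $S_+$ be the restriction of $S$ to the finite--dimensional space $\Pi F$. By density, there is a finite--dimensional space $F_c$ of compactly supported functions which $\Pi$ maps isomorphically onto $\Pi F$.

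Now let $f$ be given on $[-1,0)$. For any initial value $g_0\in F_c$, the functions $g_i:=w(-16^{-i},2^{-i}\,\cdot\,)$ satisfy $g_{i+1}=Sg_i+f_i$. Here $f_i\in F_\gamma$ depends linearly on $f$ and not on $g_0$, and $|f_i|_2\le C2^{-i\gamma}\|f\|_{0,\gamma-4}$ by scaling. We select $g_0\in F_c$ by the condition
\[
\Pi g_0=-\sum_{\nu\ge0}S_+^{-\nu-1}\Pi f_\nu .
\]
Then
\[
g_i=S^i(I-\Pi)g_0+\sum_{\nu<i}S^{i-\nu-1}(I-\Pi)f_\nu-\sum_{\nu\ge i}S_+^{i-\nu-1}\Pi f_\nu,
\]
and the spectral gap gives $|g_i|_2\le C2^{-i\gamma}\|f\|_{0,\gamma-4}$. We rescale each interval $[-16^{-i},-16^{-i-1}]$ to $[-1,-1/16]$ and apply the estimate for the Cauchy problem there. This shows that $d^{-\gamma}|w|\le C\|f\|_{0,\gamma-4}$ for $|x|\le A|t|^{1/4}$. By \eqref{Core}, $\cR_0f:=w$ has the required properties.
\end{proof}

\subsection{Formation of a Conical Point}

Let $\Gamma_*\subset\R^{n+1}$ be a closed, connected, embedded hypersurface which is smooth away from the origin and coincides with the cone $\{(x,\alpha|x|)\}$ near the origin. We use $x$ as a chart near the vertex. By a partition of unity, there is a smooth vector field $\mathsf N$ on $\R^{n+1}$ which is transversal to $\Gamma_*\setminus\{0\}$ and equals $e_{n+1}$ near the origin. After a dilation, we may assume that $\Gamma_*$ contains the piece $\{|x|\le6\}$ of the cone, and that $\mathsf N=e_{n+1}$ on it.

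For a continuous function $h$ on $\Gamma_*$ with small supremum norm, the set
\[
\Gamma_h:=\{p+h(p)\mathsf N(p):\ p\in\Gamma_*\}
\]
is an embedded hypersurface. Over $\{|x|\le6\}$ it is the graph of $\alpha|x|+h$.

\begin{thm}\label{thm:Closed}
Let $\gamma$ be as in Proposition~\ref{prop:Inverse}. For every sufficiently small $\eps>0$ there are $T\in(0,\eps)$ and a solution $\Gamma(t)=\Gamma_{h(t)}$, $t\in[-T,0)$, of \eqref{SDF} by smooth closed embedded hypersurfaces, with $|h|\le\eps$ and the following properties.
\begin{itemize}
\item[{\bf (a)}] {\bf (Near the Vertex)} Over $\{|x|\le4\}$, $\Gamma(t)$ is the graph of $u+w$, where
\[
|\nabla^iw|\le\eps\,d^{\gamma-i},\qquad 0\le i\le4 .
\]
\item[{\bf (b)}] {\bf (Away from the Vertex)} The $C^4$ norm of $h(t)$ outside $\{|x|<1\}$ is at most $\eps$. As $t\to0$, $h(t)$ converges smoothly on compact subsets of $\Gamma_*\setminus\{0\}$.
\item[{\bf (c)}] {\bf (Blow--Up)} The maximum of the curvature of $\Gamma(t)$ is comparable to $|t|^{-1/4}$. The limit at $t=0$ is a Lipschitz hypersurface with one singular point, at which it has the tangent cone $\{(x,\alpha|x|)\}$.
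\end{itemize}
\end{thm}

\begin{proof}
For $\Gamma_{h(t)}$, the flow \eqref{SDF} is a quasilinear equation $\partial_th=\cG(h)$ of order four. Over $\{|x|\le6\}$ it is equation \eqref{Graph} for $\alpha|x|+h$. Away from the vertex it has smooth coefficients, and it is uniformly parabolic for $h$ small in $C^1$. For $i\in\{1,2,3,4\}$, let $\chi_i$ be a cutoff function which equals $1$ for $|x|\le i$ and is supported in $\{|x|<i+1\}$. We set
\[
\bar h:=\chi_4\,(u-\alpha|x|)+(1-\chi_4)\,t\,\cG(0),\qquad \bar f:=\cG(\bar h)-\partial_t\bar h .
\]
Away from the vertex, $\bar h$ is smooth up to $t=0$, with $\bar h(0)=0$ and $\partial_t\bar h(0)=\cG(0)$. So $\bar f$ is smooth, and it vanishes for $|x|\le4$ and for $t=0$. For functions on $[-T,0)\times\Gamma_*$ we use the norms
\begin{align*}
\|w\|_{\mathbb E_1}&:=\|\chi_2w\|_{4,\gamma}+\|(1-\chi_2)w\|_{C^{4+1/2}_{\rm par}},\\
\|f\|_{\mathbb E_0}&:=\|\chi_2f\|_{0,\gamma-4}+\|(1-\chi_2)f\|_{C^{1/2}_{\rm par}}.
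\end{align*}
Then $\|\bar f\|_{\mathbb E_0}\to0$ as $T\to0$. The function $h=\bar h+w$ is a solution if and only if
\begin{equation}\label{Perturbed}
\cP w=\bar f+\mathcal Q(w),
\end{equation}
where $\cP:=\partial_t-\cG'(\bar h)$ and $\mathcal Q(w):=\cG(\bar h+w)-\cG(\bar h)-\cG'(\bar h)w$.

\claim{1} For small $T$, the operator $\cP$ has a right inverse $\mathbb E_0\to\mathbb E_1$ which is bounded independently of $T$.

\begin{subproof}[Proof of Claim 1]
We have $\cP=\cP_0$ for $|x|\le4$. Let $\cP_1$ be a uniformly parabolic operator, with coefficients smooth up to $t=0$, which agrees with $\cP$ outside $\{|x|<1\}$. Let $\cR_1$ be its solution operator with zero data at $t=-T$. It is bounded from $C^{1/2}_{\rm par}$ to $C^{4+1/2}_{\rm par}$, uniformly for small $T$. Put
\[
\cR f:=\chi_3\,\cR_0(\chi_2f)+(1-\chi_1)\,\cR_1\big((1-\chi_2)f\big).
\]
Then $\cP\cR f-f=[\cP,\chi_3]\cR_0(\chi_2f)-[\cP,\chi_1]\cR_1((1-\chi_2)f)$. The commutators have order three and are supported in $\{1\le|x|\le4\}$. On this set both functions on which they act vanish at $t=-T$, by Proposition~\ref{prop:Inverse}. Their spatial derivatives of order at most three therefore have $C^{1/2}_{\rm par}$ norm at most $CT^{1/8}\|f\|_{\mathbb E_0}$. Hence $\cP\cR$ is invertible for small $T$, and $\cR(\cP\cR)^{-1}$ is the desired right inverse.
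\end{subproof}

\claim{2} On a small ball of $\mathbb E_1$, whose radius does not depend on $T$,
\[
\|\mathcal Q(w)-\mathcal Q(\tilde w)\|_{\mathbb E_0}\le C\big(\|w\|_{\mathbb E_1}+\|\tilde w\|_{\mathbb E_1}\big)\|w-\tilde w\|_{\mathbb E_1}.
\]

\begin{subproof}[Proof of Claim 2]
Away from the vertex this is Taylor's formula in H\"older spaces. Near the vertex we rescale $Q(t_0,x_0)$ to unit size, using the invariance of \eqref{Graph}. The derivatives of the rescaled $u$ are bounded independently of $(t_0,x_0)$, and the rescaled $w$ has norm at most $Cd_0^{\gamma-1}\|w\|_{\mathbb E_1}$. Taylor's formula thus gives the asserted bound with the weight $d_0^{-3}d_0^{2(\gamma-1)}$. This is at most $Cd_0^{\gamma-4}$, since $\gamma>1$ and $d_0$ is bounded.
\end{subproof}

By the contraction mapping principle, \eqref{Perturbed} has a solution for small $T$, and $\|w\|_{\mathbb E_1}\le C\|\bar f\|_{\mathbb E_0}\to0$ as $T\to0$. Interior regularity shows that $\Gamma(t)$ is smooth for $t>-T$, with uniform estimates up to $t=0$ away from the vertex. Restricting to $[-T/2,0)$ and renaming $T$, we obtain (a) and (b). Since $|\nabla^2u|\le C/d$, and $H\ge c/d$ on the graph of $u$, assertion (c) follows from (a), (b) and $\gamma>1$.
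\end{proof}

\begin{cor}\label{cor:Star}
For $n\ge n_0$, there is a smooth embedded sphere in $\R^{n+1}$ whose surface diffusion flow is star--shaped and strictly mean convex throughout its existence, and becomes singular in finite time.
\end{cor}

\begin{proof}
Let $\Gamma_*$ be the boundary of a convex body of revolution which is conical near the origin, and smooth with $H>0$ elsewhere. Outside $\{|x|<1\}$ both properties follow from Theorem~\ref{thm:Closed}(b). Inside, $H\ge c/d-C\eps/d>0$. If $(0,x_*)$ is an interior point of the body on the axis, then the support function with respect to this point is
\[
\big(x_*+x\cdot\nabla(u+w)-(u+w)\big)/W .
\]
It is positive for small $\eps$, because $rU_n'-U_n$ is bounded and so $x\cdot\nabla u-u=O(|t|^{1/4})$.
\end{proof}

\subsection{Height Functions over a Reference Manifold}

We finish in the setting of \cite[Section 4.4]{LS20}. Let $\Sigma\subset\R^{n+1}$ be a smooth, closed, connected, embedded hypersurface with unit normal $\nu_\Sigma$. A height function $h$ on $\Sigma$ now describes the hypersurface $\{p+h(p)\nu_\Sigma(p):p\in\Sigma\}$.

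\begin{thm}\label{thm:Height}
There are numbers $n_0$ and $L$ with the following property. For every $n\ge n_0$, every $\Sigma\subset\R^{n+1}$ as above and every $\eps>0$, there is a smooth solution of \eqref{SDF} with maximal time of existence $T\in(0,\eps)$, whose height function satisfies
\[
|h(t,p)|\le\eps,\qquad |\nabla_\Sigma h(t,p)|\le L\qquad\text{for all }(t,p)\in[0,T)\times\Sigma .
\]
For each $\theta\in(0,1)$, the norm $|h(t)|_{C^{1+\theta}(\Sigma)}$ is comparable to $(T-t)^{-\theta/4}$ as $t\to T$.
\end{thm}

\begin{proof}
Near one of its points, write $\Sigma$ as the graph of a function $\varphi$ with $\varphi(0)=0$ and $\nabla\varphi(0)=0$. For small $s>0$, let $\Gamma_*$ be obtained from $\Sigma$ by replacing $\varphi$ with
\[
\chi_2(x/s)\,\alpha|x|+\big(1-\chi_2(x/s)\big)\varphi(x),
\]
where $0\le\chi_2\le1$ and $|\nabla\chi_2|\le2$. On $\{|x|\le4s\}$ this function has slope at most $7\alpha+o(1)$ as $s\to0$. We apply Theorem~\ref{thm:Closed} to a dilation of $\Gamma_*$, with a tolerance that is small in terms of $s$ and $\eps$, and undo the dilation. Over $\{|x|\le4s\}$ the resulting hypersurfaces are graphs with slope at most
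\[
L_n:=7\alpha_n+\sup|U_n'|+1,
\]
and elsewhere they are as close to $\Sigma$ in $C^4$ as we wish. On a ball of radius $O(s)$, the differential of the normal coordinates of $\Sigma$ differs from the identity by $O(s)$. Hence, for $s$ small, the hypersurfaces are normal graphs over $\Sigma$ with $|h|\le\eps$ and $|\nabla_\Sigma h|\le L_n+1$. By Theorem~\ref{thm:Profile}, $L:=\sup_nL_n+1$ is finite.

We shift time so that the solution lives on $[0,T)$. It is maximal by Theorem~\ref{thm:Closed}(c). The upper bound for the H\"older norm follows by interpolation between $|\nabla_\Sigma h|\le L$ and $|\nabla_\Sigma^2h|\le C(T-t)^{-1/4}$. The lower bound holds because, by Theorem~\ref{thm:Closed}(a), the normal turns through a fixed angle over a distance comparable to $(T-t)^{1/4}$.
\end{proof}

In particular, for $n\ge n_0$ the H\"older norm in the criterion for global existence \cite[Theorem 4.6(b)]{LS20} cannot be replaced by the $C^1$ norm, whichever embedded reference manifold is used.

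\end{document}
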